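\documentclass[DIV12,11pt,a4paper]{scrartcl}

\usepackage{enumerate,amsmath,amsfonts,amssymb,amsthm,cite}

\setkomafont{title}{\normalfont \LARGE}
\setkomafont{section}{\normalfont \Large \bfseries}
\setkomafont{subsection}{\normalfont \large \bfseries}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Prob}{\mathbb{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\newcommand{\mst}{\mathsf{MST}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal{G}}

\title{A Berry--Esseen Theorem for\\ Euclidean Minimum Spanning Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

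\begin{document}
\maketitle

\begin{abstract}
The cost of a minimum spanning tree on $n$ random points in $[0,1]^d$ is asymptotically normal. Kesten and Lee, who proved this in 1996, asked for the speed of convergence. The known bounds are a small power of $1/n$ in the plane and a power of $1/\log n$ in higher dimensions.

We prove the bound $O(n^{-1/2})$, which is the classical rate for sums of independent random variables. It holds in total variation distance, in every dimension $d \geq 2$, for every distance-power gradient $p>0$, and for every density that is bounded away from zero and infinity. It also holds for the cheapest network that consists of $k$ edge-disjoint spanning trees. For $k \geq 2$, we know of no earlier central limit theorem.

Previous bounds rest on estimates for critical percolation, which control how far the influence of a point can reach. Our proof needs no such estimate. We show instead that the total interaction of a point with all other locations is of constant order, however far it reaches.
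\end{abstract}

\section{Introduction}

The minimum spanning tree is the standard backbone of a wireless ad hoc network. If bridging a distance $r$ requires power $r^p$, then the cost of this tree determines, up to a factor of two, the least total power that keeps the network connected. For randomly placed devices, the cost is a random variable, and laws of large numbers give its typical value. To choose a budget that suffices with a prescribed probability, we need more: an approximation of the distribution of the cost, together with a bound on the error of this approximation.

\subsection{Problem Statement and Previous Results}

For a finite set $X \subseteq \real^d$, an edge $\{u,v\}$ has cost $\|u-v\|^p$. Let $\mst_k(X)$ be the minimum total cost of $k$ edge-disjoint spanning trees of $X$. Such trees exist if $|X| \geq 2k$, and their union survives the failure of any $k-1$ links. The case $k=1$ is the minimum spanning tree functional $\mst$. We write $\mst_k(n)$ for the value on $n$ independent random points in $[0,1]^d$.

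Steele~\cite{Steele} determined the growth rate of $\mst(n)$ for $p<d$; see Yukich~\cite{Yukich} for the general theory. De Graaf and Manthey~\cite{GM} proved complete convergence of $\mst(n)/n^{(d-p)/d}$, and of the corresponding ratio for optimal power assignments, for all $p \geq 1$. They also asked for extensions to networks of higher connectivity. Their concentration bound confines $\mst(n)$ to a window of width $n^{1/2-p/d}$, up to logarithmic factors.

Inside this window, the distribution is asymptotically normal. Alexander~\cite{Alexander} showed this for Poisson points in the plane and $p=1$. Kesten and Lee~\cite{KL} showed it for all $d \geq 2$ and $p>0$, and they asked for a quantitative version. Chatterjee and Sen~\cite{CS} gave the first one. For Poisson points and $p=1$, they bounded the Kolmogorov distance to the normal distribution by
\[
 O(n^{-\alpha}) \text{ for some small $\alpha>0$ if $d=2$}, \qquad (\log n)^{-\Theta(1)} \text{ if $d \geq 3$}.
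\]
Lachi\`eze-Rey, Peccati, and Yang~\cite{LPY} extended bounds of this type to weighted edges and to several functionals at once. These are the best bounds that we know of.

In contrast, the rate $n^{-1/2}$ is known for functionals such as the length of the nearest-neighbor graph, where the effect of adding a point is determined within a radius that has exponential tails~\cite{LPS}. For spanning trees, the effect depends on whether two neighbors of the new point are joined by a path of short edges. Near the percolation threshold, this is decided arbitrarily far away. The proofs in~\cite{CS,LPY} bound the probability of such long-range dependence, and so their rates are limited by what is known about critical percolation.

\subsection{Our Contribution}

Let $d \geq 2$, $p>0$, and $k \geq 1$ be arbitrary, and let the points have a density that is bounded away from zero and infinity. Our results are the following.
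\begin{enumerate}
\setlength{\itemsep}{0mm}
\item The total interaction of a point with all other locations, measured by second differences of $\mst_k$, has a bounded third moment on average (Theorem~\ref{thm:interaction}).
\item The variance of $\mst_k(n)$ is $\Theta(n^{1-2p/d})$, and for a standard normal $Z$,
\[
 \sup_{B \subseteq \real \text{ Borel}} \left| \Prob\left( \frac{\mst_k(n) - \E \mst_k(n)}{\sqrt{\Var \mst_k(n)}} \in B\right) - \Prob(Z \in B) \right| = O\left(\frac 1{\sqrt n}\right)
\]
(Theorem~\ref{thm:main}). For $k=1$, this answers the question of Kesten and Lee with the rate of the classical Berry--Esseen theorem.
\item The same bound holds for Poisson points, which is the setting of the earlier quantitative results (Corollary~\ref{cor:poisson}).
\end{enumerate}

The first item is the new ingredient. We describe its idea for $k=1$. Let $u$ and $v$ be two neighbors of a location $y$, and let $\tau$ be the smallest length such that edges of at most this length connect $u$ to $v$. A distant point $x$ can interact with $y$ only by lowering such a value $\tau$, and many locations $x$ may do so. Now slide $x$ to a nearby place where it is useless. Then $\tau$ returns continuously to its old value, and it changes only while the moving point is an endpoint of the edge of length $\tau$. In a sample of exchangeable points, only two points have this role. Hence the total interaction should be of constant order. To turn this into a moment bound, we prove a recursive inequality in the number of points.

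The other ingredients have known origins. The representation of the cost by component counts was used by Avram and Bertsimas~\cite{AB}. Comparing two kinds of pivotal locations by a local modification goes back to Aizenman and Grimmett~\cite{AG}. The covariance identity in Section~\ref{sec:convergence} is a form of Chatterjee's identity~\cite{Chatterjee}, and second differences are central to the normal approximation bounds of Last, Peccati, and Schulte~\cite{LPS}. Conditionally independent local configurations are a standard device for variance lower bounds, and Cong and Xia~\cite{CX} used conditional smoothing to obtain total variation bounds for stabilizing functionals.

\section{Definitions and Notation}
\label{sec:def}

We fix $d \geq 2$, $p>0$, $k \geq 1$, and $\phi \geq 1$. The points have a density $f$ on $[0,1]^d$ with $1/\phi \leq f \leq \phi$. The positive constants $c$ and $C$ may change from line to line. Like the constants in $O$-notation, they depend only on $d$, $p$, $k$, and $\phi$. We assume that $n$ is sufficiently large.

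Since $\mst_k$ is homogeneous, we may rescale the cube to $\Omega = [0,L]^d$ with $L = \lceil n^{1/d} \rceil$. The distribution $\mu$ of a rescaled point has a density between $c/n$ and $C/n$. We partition $\Omega$ into $L^d$ unit cubes, called \emph{cells}. Integrals over $x$, $y$, or $z$ are Lebesgue integrals over $\Omega$ unless stated otherwise. The closed ball of radius $t$ around $x$ is $B(x,t)$. Let $U_1, U_2, \ldots$ be independent with distribution $\mu$, and let $X_m = \{U_1, \ldots, U_m\}$. Almost surely, all pairwise distances are distinct.

We abbreviate $\F = \mst_k$, and we evaluate $\F$ only on sets of at least $2k$ points. For $x \notin X$, we write $X+x = X \cup \{x\}$ and
\[
 D_x \F(X) = \F(X+x) - \F(X).
\]
The second difference $D_x D_y \F(X)$ is symmetric in $x$ and $y$.

The \emph{rank} $r(E)$ of a finite edge set $E$ is the largest number of edges of $E$ that can be covered by $k$ forests. By the matroid union theorem, $r$ is the rank function of a matroid~\cite{Oxley}. In particular, $r$ is submodular, and the greedy algorithm computes $\F$. Let $E_t(X)$ be the set of edges of length at most $t$ between points of $X$. The greedy solution has $k(|X|-1) - r(E_t(X))$ edges longer than $t$. Thus,
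\begin{equation}
\label{eq:integral}
 \F(X) = \int_0^\infty \bigl( k(|X|-1) - r(E_t(X)) \bigr) \, \pi(dt), \qquad \text{where } \pi(dt) = p t^{p-1} \, dt.
\end{equation}
A point set $S$ is \emph{solid} in $E$ if $E$ contains $k$ edge-disjoint trees with vertex set $S$. For $k=1$, solid means connected, and the integrand in~\eqref{eq:integral} is the number of components minus one.

We write $\dtv$ for total variation distance. We use McDiarmid's inequality and the following form of the Efron--Stein inequality~\cite{BLM}: if $T$ is a function of independent variables and $T^{(i)}$ does not depend on the $i$-th variable, then $\Var T \leq \sum_i \E (T - T^{(i)})^2$.

\section{Properties of the Spanning Tree Functional}
\label{sec:properties}

We first bound the effect of adding one or two points. Then we construct local configurations inside which an added point has no effect on the outside.

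\subsection{Deterministic Properties}

\begin{lemma}
\label{lem:solid}
Let $E$ be an edge set, and let $v$ be a point that is not incident to any edge of $E$.
\begin{enumerate}[(a)]
\setlength{\itemsep}{0mm}
\item If $S$ is solid and $w \notin S$ has $k$ neighbors in $S$, then $S+w$ is solid. Every clique of at least $2k$ points is solid.
\item Adding $j \leq k$ edges at $v$ increases the rank by $j$.
\item Adding any number of edges from $v$ to a solid set increases the rank by at most $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), attach $w$ as a leaf to each of the $k$ trees, and recall that the complete graph on $2k$ vertices decomposes into $k$ Hamiltonian paths. For (b), put the new edges into different forests. For (c), let $S$ be the solid set. After adding $k$ of the edges, $S+v$ is solid. Its $k$ trees have $k|S|$ edges, which is the most that $k$ forests on $S+v$ can have. So these trees span all further edges inside $S+v$.
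\end{proof}

For $x \notin X$, let $\Sigma_x$ be the set of edges from $x$ to $X \cap B(x,t)$, where $t$ and $X$ will be clear from the context. Let
\[
 N_t(x,X) = r(E_t(X) \cup \Sigma_x) - r(E_t(X)).
\]
For $k=1$, this is the number of components within distance $t$ of $x$. The size of the gaps near $x$ is measured by
\[
 \rho(x,X) = \sup \bigl\{ t>0 : |X \cap B(w,t/4)| < 2k \text{ for some } w \in \Omega \cap B(x,t) \bigr\}.
\]
We have $\rho \leq 4 \diam \Omega$, and adding points to $X$ cannot increase $\rho$. We omit $X$ when it is clear.

\begin{lemma}[first differences]
\label{lem:first}
There is a constant $K \geq k$ such that $N_t(x,X) \leq K$ for all $t$. For $t > \rho(x,X)$, we have $N_t(x,X) = k$. Consequently, $|D_x \F(X)| \leq K \rho(x,X)^p$.
\end{lemma}

\begin{proof}
Partition $B(x,t)$ into a constant number of parts of diameter at most $t$. The points of $X$ in one part form a clique. Either there are fewer than $2k$ of them, or they form a solid set. By Lemma~\ref{lem:solid}(c), the edges from $x$ to one part therefore increase the rank by less than $2k$. Submodularity gives the first claim.

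Let $t > \rho(x,X)$. Then $X \cap B(x,t/4)$ is a clique of at least $2k$ points and hence solid. Given $u \in X \cap B(x,t)$, move the center of this ball along the segment from $x$ to $u$ in steps of length at most $t/2$. Each ball contains at least $2k$ points of $X$, and these are adjacent to all points of the next ball. By Lemma~\ref{lem:solid}(a), we can add the points of all these balls to the solid set. Doing so for every $u$ yields a solid set that contains $X \cap B(x,t)$. Now $N_t(x,X) = k$ by Lemma~\ref{lem:solid}(b) and~(c).

The last claim follows because \eqref{eq:integral} gives $D_x \F(X) = \int (k - N_t(x,X)) \, \pi(dt)$.
\end{proof}

For two new points $x$ and $y$ and $E = E_t(X)$, let
\[
 \delta_t(x,y) = r(E \cup \Sigma_x) + r(E \cup \Sigma_y) - r(E) - r(E \cup \Sigma_x \cup \Sigma_y).
\]
Neither $\Sigma_x$ nor $\Sigma_y$ contains the edge $\{x,y\}$. We have $0 \leq \delta_t \leq K$ by submodularity and Lemma~\ref{lem:first}. For $k=1$, we have $\delta_t(x,y)>0$ if and only if at least two components are within distance $t$ of both $x$ and $y$.

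\begin{definition}[interaction]
The \emph{interaction} of $x$ and $y$ is $a(x,y) = \pi(\{t : \delta_t(x,y) > 0\})$. The \emph{total interaction} of $y$ is $S(y) = \int a(x,y) \, dx$.
\end{definition}

Note that $a(x,y) = a(y,x)$.

\begin{lemma}[second differences]
\label{lem:second}
For all $X$ and $y$, we have
\[
 \int |D_x D_y \F(X)| \, dx \leq K S(y) + C \rho(y)^{p+d}.
\]
\end{lemma}

\begin{proof}
We have $D_x D_y \F(X) = \int (N_t(y,X) - N_t(y,X+x)) \, \pi(dt)$. For $t < \|x-y\|$, the integrand equals $\delta_t(x,y)$. For all $t$, it is at most $K$ in absolute value, and it vanishes for $t > \rho(y,X)$. Hence $|D_x D_y \F(X)| \leq K a(x,y) + K \rho(y)^p \mathbf 1[\|x-y\| \leq \rho(y)]$. Now integrate over $x$.
\end{proof}

\subsection{Cages}

Let $\eps = 1/(100d)$, let $e_1, \ldots, e_d$ be the unit vectors, and let
\[
 \xi_0(z) = \sum_{i=1}^d \bigl( \|z - \eps e_i\|^p + \|z + \eps e_i\|^p \bigr).
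\]
This function is unbounded, and it is real-analytic on the complement of the points $\pm \eps e_i$. The complement is connected since $d \geq 2$. So $\xi_0$ is not constant on any ball, and we can fix $z_0$ with $\|z_0\| < \eps^2/2$ and $\nabla \xi_0(z_0) \neq 0$. Let $b \in (0, \eps^2/2)$ be a sufficiently small constant.

\begin{definition}[cage]
Let $Q$ be a cell with center $q$. Its \emph{posts} are the $2d$ balls $B(q \pm \eps e_i, b)$, and its \emph{core} is the ball $B(q+z_0, b)$. The cell $Q$ is a \emph{cage} of $X$ if $X \cap Q$ consists of exactly $2k$ points in each post.
\end{definition}

\begin{lemma}
\label{lem:cage}
Let $Q$ be a cage of $X$, and let $z$ be in its core.
\begin{enumerate}[(a)]
\setlength{\itemsep}{0mm}
\item For all $y \notin Q$ and all $t$, and for every set $\Sigma$ of edges from $y$ to $X \cap B(y,t)$,
\[
 r(E_t(X+z) \cup \Sigma) - r(E_t(X+z)) = r(E_t(X) \cup \Sigma) - r(E_t(X)).
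\]
\item The value $\xi(z) = D_z \F(X)$ depends only on $z$ and $X \cap Q$.
\item There is a constant $c_0>0$ with the following property. If $z$ is drawn from $\mu$ conditioned on the core, then the distribution of $\xi(z)$ is at least $c$ times the uniform distribution on some interval of length $c_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a point $w \notin Q$, and let $h = \|w-q\| \geq 1/2$. For some $e = \pm e_i$, we have $\langle w-q, e \rangle \geq h/\sqrt d$. This implies $\|w - q - \eps e\| \leq h - \eps/\sqrt d + \eps^2$. Since $\|w-z\| \geq h - \eps^2$ and $3\eps^2 < \eps/\sqrt d$, all points of the corresponding post are closer to $w$ than $z$ is.

Let $t \geq 1/4$. Then $X \cap Q$ is a clique, and every neighbor of $z$ outside $Q$ has $2k$ neighbors in this clique. So all neighbors of $z$ lie in one solid set of $E_t(X)$. By Lemma~\ref{lem:solid}, the edges at $z$ increase the rank of $E_t(X)$ by exactly $k$, and likewise the rank of $E_t(X) \cup \Sigma$.

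Let $t < 1/4$. Then no edge of $E_t(X+z) \cup \Sigma$ joins a point in $Q$ to a point outside $Q$. The rank is the sum of the ranks inside and outside $Q$, and $z$ affects only the former, while $\Sigma$ affects only the latter.

The two cases prove (a). They also show that $N_t(z,X) = N_t(z, X \cap Q)$ for all $t$, which proves (b).

For (c), run the greedy algorithm on $(X \cap Q) + z$. It first sees the edges inside the posts, which make each post solid. Next it sees the edges at $z$, whose lengths are within $2\eps^2$ of $\eps$. It takes the $k$ shortest ones to each post, and this completes $k$ spanning trees. Thus, up to an additive constant, $\xi(z)$ is the sum over the posts of the $k$ smallest values $\|z-u\|^p$ with $u$ in the post. If $b$ is small enough, then the gradient of each such sum is close to $k \nabla \xi_0(z_0)$ throughout the core, whichever points $u$ are selected. Hence $\xi$ is $C$-Lipschitz on the core, and in the direction of $\nabla \xi_0(z_0)$ it increases at rate at least $c$.

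Consider the segments of length $b$ in this direction whose midpoints are within a small constant distance of the center of the core. The images of all these segments under $\xi$ contain a common interval $I$ of constant length $c_0$. On each segment, $\xi$ maps length measure to a measure that is at least $1/C$ times Lebesgue measure on $I$. Integrating over a cylinder of such segments proves (c), because the conditioned density of $z$ is at least $c$.
\end{proof}

\subsection{Probabilistic Properties}

For a cell $Q$ and an integer $R \geq 1$, let $Q^R$ be the box formed by the cells that are at most $R$ steps from $Q$ in every coordinate. For $x \in Q$, let $\omega(x)$ be the smallest $R$ such that $Q^R$ contains two cages. If there is no such $R$, let $\omega(x) = L$. Finally, let
\[
 \Lambda(x) = \bigl(1 + |X \cap B(x,\rho(x))|\bigr)^K.
\]

\begin{lemma}
\label{lem:moments}
Let $X = X_m$ with $n/2 \leq m \leq 3n$. Every fixed moment of $\rho(x)$, $\Lambda(x)$, and $\omega(x)$ is $O(1)$, uniformly in $x \in \Omega$. With probability $1 - O(e^{-cn})$, there are at least two cages.
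\end{lemma}

\begin{proof}
Suppose that some $t \in [2^i, 2^{i+1})$ with $i \geq 0$ belongs to the set that defines $\rho(x)$. Then a ball of radius $2^{i-3}$, centered at one of the $O(1)$ points of a fixed $2^{i-3}$-net of $\Omega \cap B(x,2^{i+1})$, contains fewer than $2k$ points. Since $t \leq 4 \diam \Omega$, this ball has $\mu$-measure at least $c2^{id}/n$. The probability of this event is thus $O(\exp(-c2^{id}))$. This bounds the moments of $\rho(x)$. The moments of $|X \cap B(x,2^i)|$ are polynomial in $2^i$, so the Cauchy--Schwarz inequality bounds the moments of $\Lambda(x)$.

For $R \leq L$, the box $Q^R$ has $\Theta(R^d)$ cells. Except with probability $O(\exp(-cR^d))$, it contains $\Theta(R^d)$ points. Condition on their number. If $R$ exceeds a suitable constant, then each cell of $Q^R$ is a cage with probability at least $c$. Moving one point changes the number of cages by at most two. By McDiarmid's inequality, $Q^R$ contains fewer than two cages with probability $O(\exp(-cR^d))$. This bounds the moments of $\omega(x)$, and $R=L$ gives the last claim.
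\end{proof}

\section{The Total Interaction of a Point}
\label{sec:interaction}

The goal of this section is the following theorem.

\begin{theorem}
\label{thm:interaction}
For $n/2 \leq m \leq 2n$, we have
\[
 \E \int \left( \int |D_x D_y \F(X_m)| \, dx \right)^3 dy = O(n).
\]
\end{theorem}

We split the total interaction of $y$ into contributions of small sets of neighbors of $y$. Then we bound each contribution by a quantity of the same kind for a sample with one more point.

\subsection{Closing Times}

Fix a location $y \notin X$. For $A \subseteq X$, let $yA$ be the set of edges from $y$ to $A$, and let $\ell_A = \max_{u \in A} \|u-y\|$. We call $A$ \emph{free at $t$} if
\[
 r(E_t(X) \cup yA) = r(E_t(X)) + |A|.
\]
Sets of at most $k$ points are always free. For $|A|>k$, the \emph{closing time} $\tau_A(X)$ is the smallest $t$ at which $A$ is not free. It exists by Lemma~\ref{lem:solid}, and it is the distance between two points of $X$. By submodularity, $A$ is free exactly for $t < \tau_A(X)$, and adding points to $X$ cannot increase $\tau_A$. For $k=1$ and $A = \{u,v\}$, the closing time is the smallest $t$ at which $u$ and $v$ are connected in $E_t(X)$.

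We call $A$ \emph{active} if $|A|>k$ and $\ell_A < \tau_A(X)$. In this case, $N_t(y,X) \geq |A| > k$ for all $t \in [\ell_A, \tau_A(X))$. Lemma~\ref{lem:first} yields
\begin{equation}
\label{eq:active}
 2 \leq |A| \leq K \qquad \text{and} \qquad \ell_A < \tau_A(X) \leq \rho(y).
\end{equation}
In particular, there are at most $\Lambda(y)$ active sets.

\begin{lemma}
\label{lem:split}
We have $\delta_t(x,y) > 0$ if and only if some active set $A$ satisfies
\[
 \max\{\ell_A, \tau_A(X+x)\} \leq t < \tau_A(X).
\]
\end{lemma}

\begin{proof}
Let $E = E_t(X)$, and let $A'$ be any maximal subset of $X \cap B(y,t)$ that is free at $t$. Then $E \cup yA'$ spans $\Sigma_y$ in the matroid. Hence
\[
 \delta_t(x,y) = r(E \cup \Sigma_x) + |A'| - r(E \cup \Sigma_x \cup yA').
\]
This is positive if and only if $A'$ is not free at $t$ in $X+x$. If it is positive, then $|A'|>k$, and we take $A = A'$. Conversely, given $A$, we choose $A' \supseteq A$. Since $A$ is not free at $t$ in $X+x$, neither is $A'$.
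\end{proof}

The contribution of an active set $A$ is
\[
 s_A(X) = \int_{\ell_A}^{\tau_A(X)} \vol\{x \in \Omega : \tau_A(X+x) \leq t\} \, \pi(dt).
\]
For all other sets, let $s_A(X) = 0$. Lemma~\ref{lem:split} implies
\begin{equation}
\label{eq:Ssum}
 S(y) \leq \sum_A s_A(X).
\end{equation}
Let $Z_A(X)$ be the set of all $z \in \Omega$ such that $\tau_A(X+z) = \|z-w\|$ for some $w \in X$. Thus, $z \in Z_A(X)$ means that $z$, once added, is an endpoint of the edge that determines the closing time. We fix
\[
 \eta = \frac{\min\{p,1\}}2 \qquad \text{and} \qquad \theta = \frac{\eta}{2d+2}.
\]

\begin{lemma}[sliding a point]
\label{lem:slide}
Assume that $X$ has at least two cages. Then every active set $A$ satisfies
\[
 s_A(X)^4 \leq 4 \int \omega(x)^{3/\theta} a(x,y) \, dx + C \int_{Z_A(X)} s_A(X+z)^{3+\eta} \, \tau_A(X+z)^{p-1} \, dz.
\]
\end{lemma}

\begin{proof}
Write $\tau = \tau_A(X)$ and $\gamma(z) = \tau_A(X+z) \leq \tau$. For $t \leq \ell_A$, let $s(t)=0$. For $\ell_A \leq t \leq \tau$, let
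\[
 s(t) = \int_{\ell_A}^{t} \vol\{x : \gamma(x) \leq t'\} \, \pi(dt').
\]
Then $s(\tau) = s_A(X)$. We need three observations.
\begin{enumerate}[(i)]
\setlength{\itemsep}{0mm}
\item The function $\gamma$ is $1$-Lipschitz, because moving $z$ by a distance $h$ changes each edge length by at most $h$. Outside $Z_A(X)$, it takes only finitely many values. Hence $\|\nabla \gamma\| \leq \mathbf 1_{Z_A(X)}$ almost everywhere.
\item We have $\gamma = \tau$ on the core of every cage that does not contain $y$. Indeed, by Lemma~\ref{lem:cage}(a), adding a point of this core leaves $A$ free at all $t \in [\ell_A, \tau)$.
\item We have $s(\gamma(z)) \leq s_A(X+z)$ for all $z$. Indeed, the integral that defines $s_A(X+z)$ runs from $\ell_A$ to $\gamma(z)$, and $\tau_A(X+z+x) \leq \gamma(x)$ for all $x$.
\end{enumerate}
The chain rule and Fubini's theorem give
\[
 s(\tau)^4 = 4 \int \int_{\gamma(x)}^{\tau} s(t)^3 \, \pi(dt) \, dx .
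\]
We split this integral according to whether $s(t)^\theta < \omega(x)$ or not.

In the first part, we have $s(t)^3 \leq \omega(x)^{3/\theta}$, and only $t \geq \ell_A$ contributes. By Lemma~\ref{lem:split}, the interval $[\max\{\ell_A, \gamma(x)\}, \tau)$ has $\pi$-measure at most $a(x,y)$. This yields the first term of the claim.

The second part equals $4 \int \Phi_{\omega(x)}(x) \, dx$, where
\[
 \Phi_R(z) = \int_{\gamma(z)}^{\tau} s(t)^3 \, \mathbf 1[s(t)^\theta \geq R] \, \pi(dt).
\]
The function $\Phi_R$ is Lipschitz. Let $Q$ be a cell on which $\omega = R$. At least one of the two cages in $Q^R$ does not contain $y$, and $\Phi_R$ vanishes on its core by~(ii). Let $\overline \Phi$ be the average of $\Phi_R$ over $Q^R$. The Poincar\'e inequality for a box states that
\[
 \int_{Q^R} |\Phi_R - \overline \Phi| \leq CR \int_{Q^R} \|\nabla \Phi_R\|.
\]
The left-hand side is at least $\overline \Phi$ times the volume of a core, which is a constant. Therefore,
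\[
 \int_Q \Phi_R \leq \vol(Q^R) \, \overline \Phi \leq C R^{d+1} \int_{Q^R} \|\nabla \Phi_R\| .
\]
For fixed $R$, every point lies in $O(R^d)$ of the boxes $Q^R$. We sum over all cells and use~(i) to obtain
\begin{align*}
 \int \Phi_{\omega(x)}(x) \, dx
 & \leq C \sum_{R \geq 1} R^{2d+1} \int_{Z_A(X)} s(\gamma(z))^3 \, \mathbf 1[s(\gamma(z))^\theta \geq R] \, \gamma(z)^{p-1} \, dz \\
 & \leq C \int_{Z_A(X)} s(\gamma(z))^{3 + (2d+2)\theta} \, \gamma(z)^{p-1} \, dz.
\end{align*}
Since $(2d+2)\theta = \eta$, observation~(iii) completes the proof.
\end{proof}

\subsection{A Recursion in the Number of Points}

Recall that $s_A$ depends on $y$, and define
\[
 M_m = \E \int \sum_{A \subseteq X_m} s_A(X_m)^4 \, dy .
\]
There are at most $(m+1)^K$ active sets, and $s_A \leq \vol(\Omega) (\diam \Omega)^p$. So for $m \leq 3n$, the quantity under the expectation is always at most $n^C$.

\begin{lemma}
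\label{lem:recursion}
For $n/2 \leq m < 3n$, we have $M_m \leq \frac 13 M_{m+1} + Cn$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:moments}, the event that $X_m$ has fewer than two cages contributes $O(1)$ to $M_m$. On the complementary event, we sum the bound of Lemma~\ref{lem:slide} over all active sets and integrate over $y$. Let $I_1$ and $I_2$ be the expectations of the two resulting terms.

To bound $I_1$, let $H(x) = \Lambda(x)^2 + \omega(x)^{6/\theta}$. The symmetry of $a$ gives
\[
 \iint \Lambda(y) \, \omega(x)^{3/\theta} a(x,y) \, dx \, dy \leq \iint \bigl(\Lambda(y)^2 + \omega(x)^{6/\theta}\bigr) a(x,y) \, dx \, dy = \int S(y) H(y) \, dy .
\]
By \eqref{eq:Ssum} and Young's inequality, $4 S(y) H(y) \leq \frac 14 \sum_A s_A^4 + C \Lambda(y) H(y)^{4/3}$. Lemma~\ref{lem:moments} now yields $I_1 \leq \frac 14 M_m + Cn$.

To bound $I_2$, we use $dz \leq Cn \, \mu(dz)$ and regard $z$ as the sample point $U_{m+1}$. Fix $y$ and the indices of the points of $A$. The quantities $s_A(X_{m+1})$ and $\tau_A(X_{m+1})$ are symmetric in the remaining $m+1-|A|$ points. Almost surely, exactly one pair of points has distance $\tau_A(X_{m+1})$, and $U_{m+1} \in Z_A(X_m)$ means that $U_{m+1}$ belongs to this pair. By exchangeability, we may replace the indicator of this event by $2/(m+1-|A|) = O(1/n)$. This cancels the factor $n$, and we get
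\[
 I_2 \leq C \E \int \sum_{A \subseteq X_{m+1} \text{ active}} s_A(X_{m+1})^{3+\eta} \, \tau_A(X_{m+1})^{p-1} \, dy .
\]
Let $\alpha = 4(p-1)/(1-\eta)$. By Young's inequality,
\[
 I_2 \leq \frac 14 M_{m+1} + C \int \E \sum_{A \subseteq X_{m+1} \text{ active}} \tau_A(X_{m+1})^{\alpha} \, dy .
\]
We claim that the last expectation is $O(1)$ for every $y$. If $p \geq 1$, then the sum is at most $\Lambda(y) \rho(y)^\alpha$ by~\eqref{eq:active}. If $p<1$, then $-2d \leq -4 < \alpha < 0$ by the choice of $\eta$, and $\tau_A^\alpha \leq \ell_A^\alpha$. The active sets with $\ell_A \geq 1$ contribute at most $\Lambda(y)$. For $h \leq 1$, the expected number of sets with $2 \leq |A| \leq K$ and $\ell_A \leq h$ is $O(h^{2d})$. So the other active sets contribute $O\bigl(\sum_{i \geq 0} 2^{-i(2d+\alpha)}\bigr) = O(1)$ in expectation. This proves the claim.

Altogether, $M_m \leq \frac 14 M_m + \frac 14 M_{m+1} + Cn$.
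\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interaction}]
Applying Lemma~\ref{lem:recursion} $n$ times gives $M_m \leq 3^{-n} M_{m+n} + O(n) = O(n)$. By \eqref{eq:Ssum} and H\"older's inequality,
\[
 S(y)^3 \leq \Lambda(y)^2 \sum_A s_A^3 \leq \sum_A s_A^4 + \Lambda(y)^9 .
\]
Hence $\E \int S(y)^3 \, dy = O(n)$. The theorem follows from Lemmas~\ref{lem:second} and~\ref{lem:moments}.
\end{proof}

\section{Convergence to the Normal Distribution}
\label{sec:convergence}

\subsection{A Covariance Identity}

Let $U_1', \ldots, U_n'$ be a second sample, independent of the first. Let $Y = X_{n-1}$, and for $0 \leq j \leq n-1$, let
\[
 Y_j = \{U_1', \ldots, U_j', U_{j+1}, \ldots, U_{n-1}\}.
\]
We define
\[
 D = \F(Y + U_n) - \F(Y) \qquad \text{and} \qquad \Delta_j = \F(Y_j + U_n) - \F(Y_j + U_n').
\]
By Lemmas~\ref{lem:first} and~\ref{lem:moments}, every fixed moment of $D$ and $\Delta_j$ is $O(1)$. Both are always at most $n^C$ in absolute value.

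Let $G$ be a bounded function of point sets. Write $\F(X_n) - \F(\{U_1', \ldots, U_n'\})$ as a telescoping sum by replacing one point at a time. Multiply by $G(X_n)$, take expectations, and swap the indices $j+1$ and $n$ in the term where $U_{j+1}$ is replaced. This gives $\Cov(G(X_n), \F(X_n)) = \sum_j \E(G(X_n) \Delta_j)$. Swapping $U_n$ and $U_n'$ shows that $\E(G(Y) \Delta_j) = 0$. Hence
\begin{equation}
\label{eq:cov}
 \Cov(G(X_n), \F(X_n)) = \sum_{j=0}^{n-1} \E\bigl( (G(X_n) - G(Y)) \Delta_j \bigr).
\end{equation}
In particular, $\sigma^2 = \Var \F(X_n)$ equals $\sum_j \E(D \Delta_j)$, and so $\sigma^2 = O(n)$.

Let $T_j$ be the expectation of $D \Delta_j$ over $U_n$ and $U_n'$ only. Thus, $T_j$ is the covariance of the two functions $x \mapsto D_x \F(Y)$ and $x \mapsto D_x \F(Y_j)$ under $\mu$. The next lemma is where Theorem~\ref{thm:interaction} enters.

\begin{lemma}
\label{lem:kernel}
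For all $j$, we have $\Var T_j = O(1/n)$.
\end{lemma}

\begin{proof}
The variable $T_j$ depends on at most $2n$ independent points. Let $y$ be one of them. Let $P$ and $P'$ be obtained from $Y$ and $Y_j$ by deleting $y$ where it occurs, and let $\widetilde T$ be the corresponding covariance. The sets $P$ and $P'$ are samples of size $n-2$ or $n-1$, and they are independent of $y$. Define
\begin{align*}
 q(x,y) & = |D_x D_y \F(P)| + |D_x D_y \F(P')|, & J(y) & = \int q(x,y) \, dx, \\
 \beta_0(x) & = K \max\{\rho(x,P), \rho(x,P')\}^p, & \beta(x) & = \beta_0(x) + \int \beta_0 \, d\mu .
\end{align*}
By Lemma~\ref{lem:first}, $\beta_0(x)$ bounds $|D_x \F|$ on each of $P$, $P'$, $Y$, and $Y_j$. Changing the two arguments of the covariance one after the other, we obtain
\[
 |T_j - \widetilde T| \leq \frac Cn \int q(x,y) \beta(x) \, dx .
\]
By the Cauchy--Schwarz inequality,
\[
 \left( \int q(x,y) \beta(x) \, dx \right)^2 \leq J(y) \int q(x,y) \beta(x)^2 \, dx \leq \int q(x,y) \bigl( J(y)^2 + \beta(x)^4 \bigr) \, dx .
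\]
Since $q$ is symmetric, the integral of the right-hand side over $y$ equals $\int (J^3 + J \beta^4)$. This is at most $\int (2J^3 + \beta^6)$, which has expectation $O(n)$ by Theorem~\ref{thm:interaction} and Lemma~\ref{lem:moments}. The density of $y$ is $O(1/n)$, so $\E(T_j - \widetilde T)^2 = O(n^{-2})$. The Efron--Stein inequality completes the proof.
\end{proof}

\subsection{Smoothing by Cages}

Next, we show that a small shift hardly changes the distribution of $\F(Y)$, even if we condition on $D$ and $\Delta_j$.

\begin{lemma}
\label{lem:smooth}
For every $j$, there is a $\sigma$-algebra $\G_j$ such that $D$ and $\Delta_j$ are $\G_j$-measurable and the following holds on an event in $\G_j$ of probability $1 - O(e^{-cn})$. We have $\Var(\F(Y) \mid \G_j) \geq cn$, and for all measurable $h \colon \real \to [-2,2]$ and all $u \in \real$,
\[
 \bigl| \E\bigl( h(\F(Y) + u) - h(\F(Y)) \mid \G_j \bigr) \bigr| \leq \frac{C|u|}{\sqrt n} + Ce^{-cn}.
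\]
\end{lemma}

\begin{proof}
Let $I$ be the larger of the index sets $\{1, \ldots, j\}$ and $\{j+1, \ldots, n-1\}$. Among the $2n$ points $U_i$ and $U_i'$, consider those in a given cell. We call the cell \emph{loaded} if they consist of $2k$ points in each post and one point in the core, and all of them are points $U_i$ with $i \in I$. Each cell is loaded with probability at least $c$. By McDiarmid's inequality, at least $cn$ cells are loaded with probability $1 - O(e^{-cn})$.

Let $\G_j$ be generated by the set of loaded cells, the indices of their core points, and the positions of all other points. Given $\G_j$, the core points $z_Q$ of the loaded cells are independent, and each is distributed as $\mu$ conditioned on its core. We apply Lemma~\ref{lem:cage}(b) to one core point at a time. It shows that each of $\F(Y)$ and $\F(Y+U_n)$ equals $\sum_Q \xi_Q(z_Q)$ plus a $\G_j$-measurable term, where $\xi_Q$ depends only on the points in the posts of $Q$. Hence $D$ is $\G_j$-measurable. If $I = \{j+1, \ldots, n-1\}$, then the same argument applies to $\Delta_j$. Otherwise, $\Delta_j$ does not involve the points $z_Q$ at all.

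By Lemma~\ref{lem:cage}(c), the conditional distribution of each $\xi_Q(z_Q)$ is a mixture that, with probability $c$, is uniform on an interval of length $c_0$. This gives the variance bound. Now condition also on the choices made in these mixtures. Except with probability $O(e^{-cn})$, the variable $\F(Y)$ then is a sum of at least $cn$ independent uniform variables of width $c_0$ and a further independent variable. The sum of the uniform variables has a log-concave density with variance at least $cn$. This density is therefore unimodal and bounded by $C/\sqrt n$. Shifting a unimodal density by $u$ changes it in total variation by at most $|u|$ times its maximum.
\end{proof}

\subsection{The Rate of Convergence}

\begin{theorem}
\label{thm:main}
Let $d \geq 2$, $p>0$, $k \geq 1$, and $\phi \geq 1$. Draw $n$ points independently according to a density $f$ on $[0,1]^d$ with $1/\phi \leq f \leq \phi$. Then $\Var \mst_k(n) = \Theta(n^{1-2p/d})$, and for a standard normal $Z$,
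\[
 \dtv\left( \frac{\mst_k(n) - \E \mst_k(n)}{\sqrt{\Var \mst_k(n)}}, \, Z \right) = O\left( \frac 1{\sqrt n} \right).
\]
The implied constants depend only on $d$, $p$, $k$, and $\phi$.
\end{theorem}

\begin{proof}
We have seen that $\sigma^2 = O(n)$. Since $\F(X_n) = \F(Y) + D$ and $D$ is $\G_0$-measurable, Lemma~\ref{lem:smooth} gives $\sigma^2 = \Omega(n)$. Undoing the scaling yields the claim about the variance. Let
\[
 W = \frac{\F(X_n) - \E \F(X_n)}{\sigma}, \qquad V = W - \frac D\sigma, \qquad T = \frac 1{\sigma^2} \sum_{j=0}^{n-1} T_j .
\]
Then $V$ is a function of $Y$, and $\E T = 1$. By Lemma~\ref{lem:kernel}, the standard deviation of $T$ is at most $\sigma^{-2} \cdot n \cdot O(n^{-1/2}) = O(n^{-1/2})$.

Fix a Borel set $B$. Stein's equation
\[
 g'(w) - w g(w) = \mathbf 1_B(w) - \Prob(Z \in B)
\]
has a bounded, absolutely continuous solution $g$ with $|g'| \leq 2$, where $g'$ is defined everywhere by the equation~\cite[Lemma~2.4]{CGS}. We have to show that $\E(g'(W) - W g(W)) = O(n^{-1/2})$.

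By \eqref{eq:cov},
\[
 \E(W g(W)) = \frac 1\sigma \sum_j \E\bigl( (g(W) - g(V)) \Delta_j \bigr) = \frac 1{\sigma^2} \sum_j \int_0^1 \E\bigl( g'(V + \lambda D/\sigma) \, D \Delta_j \bigr) \, d\lambda .
\]
In the $j$-th term, we condition on $\G_j$ and apply Lemma~\ref{lem:smooth} with $u = \lambda D$. Replacing $g'(V + \lambda D/\sigma)$ by $g'(V)$ then changes the expectation by at most
\[
 C n^{-1/2} \E(D^2 |\Delta_j|) + C n^C e^{-cn} = O(n^{-1/2}).
\]
Since $V$ does not depend on $U_n$ or $U_n'$, we obtain $\E(W g(W)) = \E(g'(V) T) + O(n^{-1/2})$. In the same way, Lemma~\ref{lem:smooth} with $u = D$ gives $\E g'(W) = \E g'(V) + O(n^{-1/2})$. Therefore,
\[
 \bigl| \E(g'(W) - W g(W)) \bigr| \leq 2 \E|1 - T| + O(n^{-1/2}) = O(n^{-1/2}),
\]
uniformly in $B$.
\end{proof}

\subsection{Poisson Points}

\begin{corollary}
\label{cor:poisson}
Theorem~\ref{thm:main} also holds for a Poisson process of intensity $nf$ on $[0,1]^d$, where we set $\mst_k = 0$ if there are fewer than $2k$ points.
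\end{corollary}

\begin{proof}
We keep the scaling of Section~\ref{sec:def}. Let $\kappa_m$ and $v_m$ be the mean and the variance of $\F(X_m)$, and consider $|m-n| \leq n/3$. We have $\kappa_{m+1} - \kappa_m = O(1)$ by Lemmas~\ref{lem:first} and~\ref{lem:moments}. Theorem~\ref{thm:interaction} gives
\[
 \kappa_{m+2} - 2\kappa_{m+1} + \kappa_m = \E \iint D_x D_y \F(X_m) \, \mu(dx) \, \mu(dy) = O(1/n).
\]
Let $H = \int D_x \F(X_m) \, \mu(dx)$. The Efron--Stein inequality and Theorem~\ref{thm:interaction} give $\Var H = O(1/n)$. Hence $v_{m+1} - v_m = 2 \Cov(\F(X_m), H) + O(1) = O(1)$. With $\lambda = \kappa_{n+1} - \kappa_n$, we conclude that
\begin{equation}
\label{eq:expansion}
 \kappa_m = \kappa_n + \lambda (m-n) + O\bigl((m-n)^2/n\bigr) \qquad \text{and} \qquad v_m = v_n + O(|m-n|).
\end{equation}
By Theorem~\ref{thm:main} and \eqref{eq:expansion}, the total variation distance between $\F(X_m)$ and $\kappa_n + \lambda(m-n) + \sqrt{v_n} Z$ is
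\[
 O\bigl( n^{-1/2} + (m-n)^2 n^{-3/2} + |m-n|/n \bigr).
\]

Let $N$ be Poisson distributed with mean $n$ and independent of everything else. The event $|N-n| > n/3$ has exponentially small probability, and it contributes an exponentially small amount to the first two moments of $\F(X_N)$. Averaging over $m=N$ shows that $\F(X_N)$ is within $O(n^{-1/2})$ of $\kappa_n + \lambda(N-n) + \sqrt{v_n} Z$ in total variation.

By the $L^1$ version of the Berry--Esseen theorem~\cite{CGS}, we can couple $N$ with a standard normal $Z'$, independently of $Z$, such that $\E|N - n - \sqrt n Z'| = O(1)$. Shifting $\sqrt{v_n} Z$ by $u$ changes its distribution by $O(|u|/\sqrt n)$. So $\F(X_N)$ is within $O(n^{-1/2})$ of the normal distribution with mean $\kappa_n$ and variance $v_n + \lambda^2 n = \Theta(n)$.

Finally, \eqref{eq:expansion} gives $\E \F(X_N) = \kappa_n + O(1)$ and $\Var \F(X_N) = v_n + \lambda^2 n + O(\sqrt n)$. Using these exact values instead changes the normal distribution by $O(n^{-1/2})$.
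\end{proof}

\section{Conclusions and Open Problems}

The cost of a Euclidean minimum spanning tree, and of $k$ edge-disjoint spanning trees, approaches the normal distribution at the rate $O(n^{-1/2})$ in every dimension $d \geq 2$. The proof rests on one structural fact: the interaction of two points is governed by a few closing times, and each closing time is determined by a single edge. Because of this, we never need to know how far away that edge is.

The following questions are not answered here.
\begin{enumerate}
\setlength{\itemsep}{0mm}
\item We have proved only an upper bound. We expect that the order $n^{-1/2}$ is exact unless the third cumulant vanishes to leading order. Is there an Edgeworth expansion that confirms this?
\item Does the same rate hold for the power assignment that is derived from the minimum spanning tree, or for the number of leaves of the tree? These functionals jump when the tree changes, so Lemma~\ref{lem:slide} does not apply to them.
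\item Our argument depends on the matroid structure. Can it be adapted to optimal power assignments or to traveling salesman tours, in particular for $d \geq 3$?
\end{enumerate}

\end{document}
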